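\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{DEF}{Definition}

\renewcommand{\restriction}{\mathbin\upharpoonright}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\vspec}{Vspec}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\p}{P}
\DeclareMathOperator{\add}{Add}
\newcommand\s{\subseteq}
\newcommand\sq{\sqsubseteq}
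\newcommand\br{\blacktriangleright}
\newcommand\B{\mathcal B}
\newcommand\bb{\mathbf b}
\newcommand\conc{{}^\smallfrown}

\title{The spectrum of vanishing levels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Vanishing levels, Souslin tree, subtle set, proxy principle, weakly compact cardinal}
\subjclass[2020]{Primary 03E05. Secondary 03E35, 03E45, 03E55}

\begin{document}
\begin{abstract}
Rinot, Yadai and You determined when, in $\mathsf L$, the set $V(\mathbf T)$ of vanishing levels of a
$\kappa$-Souslin tree can be empty, and when it can contain all nonzero limit ordinals below $\kappa$.
We solve the realization problem in $\mathsf L$, modulo clubs, for every subset of $\kappa$,
both for normal Souslin trees and for uniformly homogeneous ones.
In $\mathsf{ZFC}$, the sets realized by normal trees at a strongly inaccessible cardinal are exactly the non-subtle sets of limit ordinals.
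Finally, starting from a weakly compact cardinal, we force a strongly inaccessible $\kappa$ at which every
subset of $\acc(\kappa)$ is realized by a $\kappa$-Aronszajn tree, although no $\kappa$-Souslin tree exists.
In particular, the Souslin hypothesis at a strongly inaccessible cardinal does not imply weak compactness.
\end{abstract}
\maketitle

\section{Introduction}

In what follows, $\kappa$ is always a regular uncountable cardinal.
A \emph{$\kappa$-tree} is a tree of height $\kappa$ with levels of size less than $\kappa$.
It is \emph{$\kappa$-Aronszajn} if it has no chain of size $\kappa$,
and \emph{$\kappa$-Souslin} if it also has no antichain of size $\kappa$.
An \emph{$\alpha$-branch} is a chain that meets precisely the levels below $\alpha$.
A branch with no upper bound is called \emph{vanishing}.

\begin{DEF}[\cite{RS,RYY}]
Let $\mathbf T$ be a $\kappa$-tree and let $\alpha<\kappa$ be a nonzero limit ordinal.
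Put $\alpha$ in $V^-(\mathbf T)$ if some $\alpha$-branch vanishes,
and put $\alpha$ in $V(\mathbf T)$ if each node of height below $\alpha$ lies on a vanishing $\alpha$-branch.
The \emph{spectrum} $\vspec(\kappa)$ consists of the sets $V(\mathbf T)$ for normal $\kappa$-trees $\mathbf T$.
\end{DEF}

Rinot and Shalev \cite{RS} introduced $V(\mathbf T)$ in order to extract guessing principles from Souslin trees.
Rinot, Yadai and You \cite{RYY} then studied which sets arise in this way.
Their Theorems A and B settle the two extreme cases in $\mathsf L$, for $\kappa$ not weakly compact.
The empty set is realized by a normal $\kappa$-Souslin tree iff $\kappa$ is not the successor of a cardinal of countable cofinality,
and $\acc(\kappa)$ is so realized iff $\kappa$ is not subtle.
Between the extremes, they realized certain nonreflecting stationary sets and certain finite unions of sets $E^\kappa_\chi$ \cite[\S4, \S5]{RYY}.
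Later, Rinot, You and Yuan \cite{RYuan} realized $\acc(\kappa)$ by a Souslin tree in a model where all $C$-sequences over $\kappa$ are trivial.

Our first result decides the problem in $\mathsf L$ for all sets.
Write $S\equiv S'$ if the symmetric difference of $S$ and $S'$ is nonstationary in $\kappa$.

\begin{mainthm}\label{thma}
Assume $\mathsf V=\mathsf L$ and that $\kappa$ is not weakly compact. For $S\s\acc(\kappa)$, the following are equivalent:
\begin{enumerate}
\item $S\equiv V(\mathbf T)$ for some normal $\kappa$-Souslin tree $\mathbf T$;
\item $S\equiv V(\mathbf T)$ for some normal splitting $\kappa$-tree $\mathbf T$;
\item if $\kappa$ is inaccessible, then $S$ is not subtle;
and if $\kappa=\lambda^+$ with $\cf(\lambda)=\omega$, then $E^\kappa_\omega\setminus S$ is nonstationary.
\end{enumerate}
Moreover, under $(3)$, the tree in $(1)$ can be taken to satisfy $V(\mathbf T)=S$ exactly,
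provided that $E^\kappa_\omega\s S$ in the case $\kappa=\lambda^+$ with $\cf(\lambda)=\omega$.
\end{mainthm}

The two theorems quoted above correspond to $S=\emptyset$ and $S=\acc(\kappa)$.
For a new instance, in $\mathsf L$ \emph{every} subset of $\acc(\omega_2)$ is equal to $V(\mathbf T)$ for a normal $\aleph_2$-Souslin tree $\mathbf T$.

The trees of Theorem~\ref{thma} are built from homogeneous ones. These have a smaller spectrum, which we also compute.

\begin{mainthm}\label{thmb}
Assume $\mathsf V=\mathsf L$ and that $\kappa$ is not weakly compact. For $S\s\acc(\kappa)$, the following are equivalent:
\begin{enumerate}
\item $S\equiv V(\mathbf T)$ for some uniformly homogeneous $\kappa$-Souslin tree $\mathbf T$;
\item $S\equiv V^-(\mathbf T)$ for some normal $\kappa$-Aronszajn tree $\mathbf T$;
\item $S$ is stationary; if $\kappa$ is inaccessible, then $S$ is not subtle;
and if $\kappa=\lambda^+$, then $E^\kappa_{\ge\cf(\lambda)}\setminus(S\cup\tr(S))$ is nonstationary.
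\end{enumerate}
\end{mainthm}

For example, let $x$ be a nonempty set of infinite regular cardinals below $\kappa=\lambda^+$.
Then $\bigcup_{\chi\in x}E^\kappa_\chi$ satisfies these conditions iff $\min(x)\le\cf(\lambda)$.
The case of a finite $x$ with $\max(x)\le\cf(\lambda)$ is covered by \cite[Corollary~5.1]{RYY}.

At inaccessible cardinals, the spectrum can be computed with no extra hypothesis if the trees are not required to be Souslin.

\begin{mainthm}\label{thmc}
If $\kappa$ is strongly inaccessible, then $\vspec(\kappa)$ is the family of all non-subtle subsets of $\acc(\kappa)$.
\end{mainthm}

One may therefore ask how much of Theorem~\ref{thma} survives outside $\mathsf L$ at an inaccessible that is not weakly compact.
The implication $(2)\implies(1)$ can fail for all sets simultaneously.

\begin{mainthm}\label{thmd}
If a weakly compact cardinal is consistent, then it is consistent that there is a strongly inaccessible $\kappa$ such that:
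\begin{itemize}
\item every $S\s\acc(\kappa)$ is equal to $V(\mathbf T)$ for a normal splitting $\kappa$-Aronszajn tree $\mathbf T$;
\item there are no $\kappa$-Souslin trees.
\end{itemize}
\end{mainthm}

This $\kappa$ is not weakly compact. By Jensen \cite{Jen}, in $\mathsf L$ an inaccessible cardinal with no Souslin tree is weakly compact.
Whether that is a theorem of $\mathsf{ZFC}$ is a well-known question, recorded for instance in \cite{MO}.
Theorem~\ref{thmd} gives a negative answer, and we know of no earlier one.
We do not settle \cite[Question~2.31]{RYY}, which asks for a model in which $\kappa$-Souslin trees exist and all of them have nonstationary $V(\mathbf T)$.

\subsection{Organization of this paper}
Section~\ref{sec2} contains the two restrictions on $V(\mathbf T)$ that appear in the theorems above.
Section~\ref{sec3} gives two constructions of trees with prescribed vanishing levels, and proves Theorem~\ref{thmc}.
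Section~\ref{sec4} applies them in $\mathsf L$ to prove Theorems \ref{thma} and \ref{thmb}.
Section~\ref{sec5} proves Theorem~\ref{thmd}.

\subsection{Notation and conventions}
We mostly follow \cite{RYY}, whose results are numbered here as in the preprint of September 2023.
For a set of ordinals $C$, $\acc(C)$ is the set of nonzero $\alpha\in C$ with $\sup(C\cap\alpha)=\alpha$, and $\nacc(C):=C\setminus\acc(C)$.
The set of $\alpha<\kappa$ of cofinality $\chi$ is $E^\kappa_\chi$; the sets $E^\kappa_{\ge\chi}$ and $E^\kappa_{>\chi}$ are defined similarly.
For $S\s\kappa$, $\tr(S)$ is the set of $\alpha\in E^\kappa_{>\omega}$ such that $S\cap\alpha$ is stationary in $\alpha$.
Note that $S\equiv S'$ implies $\tr(S)\equiv\tr(S')$.
A set $S\s\kappa$ is \emph{subtle} if, for every club $D\s\kappa$ and every choice of $A_\alpha\s\alpha$ for $\alpha\in S\cap D$,
there are $\alpha<\beta$ in $S\cap D$ with $A_\alpha=A_\beta\cap\alpha$.

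A sequence $\langle C_\alpha\mid\alpha\in\acc(\kappa)\rangle$ is \emph{coherent} if each $C_\alpha$ is a club in $\alpha$
and $C_\beta=C_\alpha\cap\beta$ whenever $\beta\in\acc(C_\alpha)$. We use three principles.
\begin{itemize}
\item $\square_\lambda$: there is a coherent sequence over $\lambda^+$ with $\otp(C_\alpha)\le\lambda$ for all $\alpha$.
\item $\square(E)$: there is a coherent sequence over $\kappa$ with $\acc(C_\alpha)\cap E=\emptyset$ for all $\alpha$.
\item $\p(\kappa,2,{\sq},\kappa,\{X\})$, the proxy principle of \cite{BR}: $\diamondsuit(\kappa)$ holds, and there is a coherent sequence over $\kappa$ with the following property.
For all cofinal sets $B_i\s\kappa$ ($i<\kappa$), there are stationarily many $\alpha\in X$ such that $\sup(\nacc(C_\alpha)\cap B_i)=\alpha$ for every $i<\alpha$.
\end{itemize}

A $\kappa$-tree is \emph{normal} if every node has extensions at all higher levels,
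and \emph{splitting} if every node has at least two immediate successors.
We write $T_\alpha$ for the $\alpha$th level and $T\restriction\alpha$ for the union of the lower levels.
For normal $\kappa$-trees, the disjoint sum and the levelwise product are normal $\kappa$-trees, and by \cite[Propositions 2.26 and 2.28]{RYY},
\begin{equation}\label{ops}
V(\mathbf T+\mathbf T')=V(\mathbf T)\cap V(\mathbf T'),\qquad V(\mathbf T\otimes\mathbf T')=V(\mathbf T)\cup V(\mathbf T').
\end{equation}

A \emph{streamlined} tree is a set $T\s{}^{<\kappa}H_\kappa$ closed under initial segments and ordered by inclusion.
For a limit $\alpha$, $\B(T\restriction\alpha)$ is the set of functions with domain $\alpha$ whose proper initial segments all lie in $T$.
Thus $\alpha\in V^-(T)$ iff $T_\alpha\neq\B(T\restriction\alpha)$.
For sequences $s,t$ with $\dom(s)\le\dom(t)$, $s*t$ is obtained from $t$ by replacing $t\restriction\dom(s)$ with $s$.
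A streamlined tree is \emph{uniformly homogeneous} if it is closed under $*$.
Such a tree is normal. It also satisfies $V(T)=V^-(T)$, because $x*f$ is in $\B(T\restriction\alpha)\setminus T_\alpha$ whenever $f$ is and $x\in T\restriction\alpha$.

\section{Two obstructions}\label{sec2}

The first obstruction concerns inaccessible cardinals.
The next lemma is a variant of \cite[Lemma~2.17]{RYY}; we need Clause~(2) with no exceptional levels.

\begin{lemma}\label{subtle}
For $\kappa$ strongly inaccessible and $S\s\acc(\kappa)$, the following are equivalent:
\begin{enumerate}
\item $S$ is not subtle;
\item $S\s V^-(K)$ for some streamlined $\kappa$-tree $K$;
\item $S\setminus V^-(\mathbf K)$ is nonstationary for some $\kappa$-tree $\mathbf K$.
\end{enumerate}
Consequently, the union of two non-subtle subsets of $\acc(\kappa)$ is not subtle.
\end{lemma}
\begin{proof}
$(1)\implies(2)$: Let $D$ and $\langle A_\alpha\mid\alpha\in S\cap D\rangle$ witness (1). For $\alpha\in S$ and $\xi<\alpha$, put
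$$\eta_\alpha(\xi):=\begin{cases}
(0,A_\alpha\cap\xi),&\text{if }\alpha\in D;\\
(1,\alpha),&\text{if }\alpha\notin D\text{ and }\xi\ge\sup(D\cap\alpha);\\
(2,0),&\text{otherwise}.
\end{cases}$$
Let $K$ consist of the proper initial segments of the $\eta_\alpha$'s,
together with all constant sequences of length less than $\kappa$ with value $(2,0)$.
A node of $K_\alpha$ takes only values of the forms $(0,a)$ with $a\s\alpha$, $(1,\beta)$ with $\beta<\min(D\setminus(\alpha+1))$, and $(2,0)$.
So $K$ is a $\kappa$-tree.

Let $\alpha\in S$. Then $\eta_\alpha\in\B(K\restriction\alpha)$, and $\eta_\alpha$ is not constantly $(2,0)$.
Suppose that $\eta_\alpha=\eta_\beta\restriction\alpha$ for some $\beta\in S$ above $\alpha$.
If $\alpha\in D$, then $\beta\in D$ and $A_\alpha=A_\beta\cap\alpha$, which is impossible.
If $\alpha\notin D$, then $\eta_\alpha$ takes the value $(1,\alpha)$ and $\eta_\beta$ does not. Hence $\eta_\alpha\notin K$.

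$(2)\implies(3)$ is trivial.

$(3)\implies(1)$: We may assume that the underlying set of $\mathbf K$ is $\kappa$.
Fix a club $D$ such that $S\cap D\s V^-(\mathbf K)$ and $K\restriction\alpha=\alpha$ for all $\alpha\in D$.
For $\alpha\in S\cap D$, let $A_\alpha$ be a vanishing $\alpha$-branch.
If $\alpha<\beta$ are in $S\cap D$, then $A_\beta\cap\alpha$ has an upper bound, so it is not $A_\alpha$.

The last assertion follows from (3), since $V^-(\mathbf K+\mathbf K')=V^-(\mathbf K)\cup V^-(\mathbf K')$.
\end{proof}

The second obstruction concerns successor cardinals. It is proved by the counting argument of \cite[Lemma~2.9]{RYY}.

\begin{lemma}\label{count}
Suppose that $\kappa=\lambda^+$ and that $\mathbf T$ is a normal $\kappa$-tree that is splitting or Aronszajn.
Then $E^\kappa_{\ge\cf(\lambda)}\setminus(V(\mathbf T)\cup\tr(V^-(\mathbf T)))$ is nonstationary.
\end{lemma}
\begin{proof}
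In either case, every node has two incomparable extensions.
Given a node $x$, choose an increasing sequence $\langle\beta_i\mid i\le\lambda\rangle$ with $\beta_0=\h(x)$
such that each node of level $\beta_i$ has two extensions of level $\beta_{i+1}$.
Fix $y\in T_{\beta_\lambda}$ above $x$.
For each $i<\lambda$, some node of $T_{\beta_\lambda}$ has the same predecessor as $y$ at level $\beta_i$ but not at level $\beta_{i+1}$.
So $x$ has $\lambda$ many extensions in $T_{\beta_\lambda}$.
It follows that there is $g:\kappa\to\kappa$ such that every node of level $\beta$ has $\lambda$ many extensions at each level from $g(\beta)$ on.

Suppose that $\alpha\in E^\kappa_{\ge\cf(\lambda)}$ is closed under $g$ and lies outside $V(\mathbf T)\cup\tr(V^-(\mathbf T))$. Put $\chi:=\cf(\alpha)$.
Fix $x\in T\restriction\alpha$ that lies on no vanishing $\alpha$-branch.
Choose an increasing continuous sequence $\langle\alpha_i\mid i\le\chi\rangle$ from $\h(x)$ to $\alpha$
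such that $\alpha_{i+1}\ge g(\alpha_i)$ for all $i<\chi$, and $\alpha_i\notin V^-(\mathbf T)$ for all limit $i<\chi$.
Starting from $x$, we can recursively choose nodes $t_\sigma\in T_{\alpha_i}$ for $\sigma\in{}^i\lambda$ and $i\le\chi$,
so that $\sigma\mapsto t_\sigma$ is order-preserving and injective.
Indeed, the branches encountered at limit steps, including the last step, do not vanish.
Then $|T_\alpha|\ge\lambda^{\cf(\lambda)}\ge\kappa$, a contradiction.
\end{proof}

\section{Realizing a prescribed set}\label{sec3}

This section contains two constructions of uniformly homogeneous trees.
Both code the branches of an auxiliary streamlined $\kappa$-tree $K$ along a coherent sequence, an idea taken from \cite[Theorem~3.7]{RYY}.
In both, we put
\begin{equation}\label{succ}
T_0:=\{\emptyset\},\qquad T_{\alpha+1}:=\{t\conc\langle z\rangle\mid t\in T_\alpha,\ z\in K_\alpha\cup\{0,1\}\}.
\end{equation}
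The resulting tree is splitting, so it is Souslin as soon as it has no antichain of size $\kappa$.

We use diamond in the following form.
If $\diamondsuit(E)$ holds, then $|H_\kappa|=\kappa$, and routine coding gives a sequence $\langle(x_\beta,\Omega_\beta)\mid\beta\in E\rangle$ such that,
for every streamlined $\kappa$-tree $T$, every $x\in T$ and every $A\s T$,
there are stationarily many $\beta\in E$ with $x_\beta=x$ and $\Omega_\beta=A\cap(T\restriction\beta)$.

In the first construction, no branch is omitted at levels outside $S$.
The point is that at a level where $S$ reflects, the earlier omissions leave only canonical branches.
Such a level is therefore small, and it can be used to seal antichains.
The method of sealing in the presence of homogeneity is that of \cite[Proposition~2.5]{BR} and \cite[Theorem~5.9]{RYY}.

\begin{thm}\label{first}
Suppose that:
\begin{itemize}
\item $K$ is a streamlined $\kappa$-tree and $S\s V^-(K)$;
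\item $\p(\kappa,2,{\sq},\kappa,\{X\})$ holds for some $X\s S\cup\tr(S)$;
\item every $\alpha\in\acc(\kappa)\setminus S$ satisfies at least one of the following:
\begin{enumerate}
\item[(i)] $\mu^{\cf(\alpha)}<\kappa$ for all $\mu<\kappa$;
\item[(ii)] $\alpha\in\tr(S)$ and $|\B(K\restriction\alpha)|<\kappa$.
\end{enumerate}
\end{itemize}
Then there is a splitting, uniformly homogeneous $\kappa$-Souslin tree $T$ with $V(T)=S$.
\end{thm}
\begin{proof}
Let $\langle C_\alpha\mid\alpha\in\acc(\kappa)\rangle$ witness the proxy principle. We may assume that $0\in C_\alpha$ for all $\alpha$.
Fix a diamond sequence $\langle(x_\beta,\Omega_\beta)\mid\beta<\kappa\rangle$ as above,
and a well-ordering of $H_\kappa$, to which the word ``least'' will refer.

We define the levels of $T$ by recursion, keeping them nonempty and of size less than $\kappa$, and keeping the tree uniformly homogeneous.
At each limit $\alpha$ we also define $\bb^{\alpha,\eta}\in\B(T\restriction\alpha)$ for every $\eta\in\B(K\restriction\alpha)$,
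and we arrange that $\bb^{\alpha,\eta}\in T_\alpha$ whenever $\eta\in K_\alpha$.
Successor levels are given by \eqref{succ}.

Let $\alpha\in\acc(\kappa)$ and $\eta\in\B(K\restriction\alpha)$.
Define an increasing sequence of nodes $b_\beta\in T_\beta$, for $\beta\in C_\alpha$, starting with $b_0:=\emptyset$.

$\br$ Suppose that $\gamma<\beta$ are consecutive points of $C_\alpha$. Put $s:=b_\gamma\conc\langle\eta\restriction\gamma\rangle$.
If $x_\beta\in T\restriction\gamma$ and some $t\in T_\beta$ extends both $x_\beta*s$ and an element of $\Omega_\beta$,
let $b_\beta:=s*t$ for the least such $t$. Otherwise, let $b_\beta$ be the least element of $T_\beta$ extending $s$.

$\br$ Suppose that $\beta\in\acc(C_\alpha)$. Let $b_\beta$ be the union of the earlier terms.
As $C_\alpha\cap\beta=C_\beta$, the recursion so far is the one that defined $\bb^{\beta,\eta\restriction\beta}$.
As $\eta\restriction\beta\in K_\beta$, we get $b_\beta=\bb^{\beta,\eta\restriction\beta}\in T_\beta$.

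Let $\bb^{\alpha,\eta}:=\bigcup_{\beta\in C_\alpha}b_\beta$. By construction,
\begin{align}
\bb^{\alpha,\eta}(\gamma)&=\eta\restriction\gamma&&\text{for }\gamma\in C_\alpha,\label{code}\\
\bb^{\alpha,\eta}\restriction\beta&=\bb^{\beta,\eta\restriction\beta}&&\text{for }\beta\in\acc(C_\alpha).\label{cohere}
\end{align}
Now put
$$T_\alpha:=\begin{cases}
\{x*\bb^{\alpha,\eta}\mid x\in T\restriction\alpha,\ \eta\in K_\alpha\},&\text{if }\alpha\in S;\\
\B(T\restriction\alpha),&\text{otherwise}.
\end{cases}$$
This preserves uniform homogeneity, and $T_\alpha$ contains $\bb^{\alpha,\eta}$ for all $\eta\in K_\alpha$.

\begin{claim}\label{canonical}
If $\alpha\in S\cup\tr(S)$, then every $f\in T_\alpha$ has the form $x*\bb^{\alpha,\eta}$ with $x\in T\restriction\alpha$ and $\eta\in\B(K\restriction\alpha)$.
\end{claim}
\begin{proof}
We may assume that $\alpha\in\tr(S)$, so that $S\cap\acc(C_\alpha)$ is stationary in $\alpha$.
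For $\beta$ in this set, write $f\restriction\beta=y^\beta*\bb^{\beta,\eta^\beta}$ with $y^\beta\in T\restriction\beta$ and $\eta^\beta\in K_\beta$.
By pressing down, there are a cofinal $Z\s S\cap\acc(C_\alpha)$ and $\varepsilon<\min(Z)$ such that $\dom(y^\beta)\le\varepsilon$ for all $\beta\in Z$.

For $\beta\in Z$ and $\gamma\in C_\alpha\cap[\varepsilon,\beta)$, Equation~\eqref{code} gives $\eta^\beta\restriction\gamma=f(\gamma)$.
These $\gamma$ are cofinal in $\beta$, so $\eta^\beta\s\eta^{\beta'}$ for all $\beta<\beta'$ in $Z$.
Thus $\eta:=\bigcup_{\beta\in Z}\eta^\beta$ is in $\B(K\restriction\alpha)$.
By \eqref{cohere}, $f$ agrees with $\bb^{\alpha,\eta}$ on $[\varepsilon,\beta)$ for every $\beta\in Z$.
So $f=(f\restriction\varepsilon)*\bb^{\alpha,\eta}$.
\end{proof}

It follows that $|T_\alpha|<\kappa$. This is clear for $\alpha\in S$.
In case (i), $|T_\alpha|\le|T\restriction\alpha|^{\cf(\alpha)}$, and in case (ii), $|T_\alpha|\le|T\restriction\alpha|\cdot|\B(K\restriction\alpha)|$.
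The recursion is complete.

No branch vanishes at a level outside $S$. For $\alpha\in S$, pick $\eta\in\B(K\restriction\alpha)\setminus K_\alpha$.
By \eqref{code}, $\bb^{\alpha,\eta}$ does not agree on a tail with $\bb^{\alpha,\eta'}$ for any $\eta'\in K_\alpha$.
Hence $\bb^{\alpha,\eta}\notin T_\alpha$. Therefore $V(T)=V^-(T)=S$.

\begin{claim}
Every maximal antichain $A\s T$ has size less than $\kappa$.
\end{claim}
\begin{proof}
For $x\in T$, let $B_x$ be the set of $\beta\in\acc(\kappa)$ such that $x_\beta=x$, $\Omega_\beta=A\cap(T\restriction\beta)$,
and this last set is a maximal antichain in $T\restriction\beta$. Each $B_x$ is stationary.
Enumerate $T$ in type $\kappa$. For club many $\alpha$, the first $\alpha$ nodes are those of $T\restriction\alpha$.
So there is $\alpha\in X$ with $\sup(\nacc(C_\alpha)\cap B_x)=\alpha$ for all $x\in T\restriction\alpha$.

By Claim~\ref{canonical}, an arbitrary node of $T_\alpha$ can be written as $x*\bb^{\alpha,\eta}$.
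Choose consecutive points $\gamma<\beta$ of $C_\alpha$ with $\dom(x)<\gamma$ and $\beta\in B_x$,
and let $s$ be as in the definition of $b_\beta$.
The node $x*s\in T\restriction\beta$ is comparable with an element of $\Omega_\beta$.
By normality, $b_\beta=s*t$ for some $t\in T_\beta$ that extends both $x*s$ and an element of $A$.
Then $x*\bb^{\alpha,\eta}$ extends $x*(s*t)=t$.
So every node of $T_\alpha$ extends an element of $A\cap(T\restriction\alpha)$, and hence $A\s T\restriction\alpha$.
\end{proof}
Thus $T$ is Souslin.
\end{proof}

At an inaccessible cardinal the sizes of levels take care of themselves, and the second construction omits far fewer branches.

\begin{thm}\label{second}
Suppose that $\kappa$ is strongly inaccessible and $S\s\acc(\kappa)$ is not subtle.
\begin{enumerate}
\item There is a splitting, uniformly homogeneous $\kappa$-tree $T$ with $V(T)=S$.
\item If $\square(E)$ and $\diamondsuit(E)$ hold for some stationary $E\s S$, then $T$ can be taken to be Souslin.
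\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{subtle}, fix a streamlined $\kappa$-tree $K$ and functions $\eta_\alpha\in\B(K\restriction\alpha)\setminus K_\alpha$ for $\alpha\in S$.
For (1), put $E:=\emptyset$ and $C_\alpha:=\alpha$.
For (2), let $\langle C_\alpha\mid\alpha\in\acc(\kappa)\rangle$ witness $\square(E)$, and let $\langle\Omega_\alpha\mid\alpha\in E\rangle$ come from $\diamondsuit(E)$ as above.
In both cases the $C_\alpha$'s are coherent and $\acc(C_\alpha)\cap E=\emptyset$.

Successor levels are given by \eqref{succ}. Let $\alpha\in\acc(\kappa)$.
Call $f\in\B(T\restriction\alpha)$ \emph{forbidden} if $\alpha\in S$ and $f(\gamma)=\eta_\alpha\restriction\gamma$ for all large enough $\gamma\in C_\alpha$.
This depends only on a tail of $f$.

$\br$ Suppose that $\alpha\in E$ and there is a non-forbidden $b\in\B(T\restriction\alpha)$ such that
$x*b$ extends an element of $\Omega_\alpha$ for every $x\in T\restriction\alpha$.
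Choose one such $b$, and put $T_\alpha:=\{x*b\mid x\in T\restriction\alpha\}$.

$\br$ Otherwise, let $T_\alpha$ be the set of non-forbidden elements of $\B(T\restriction\alpha)$.

Both options preserve uniform homogeneity and give $|T_\alpha|<\kappa$.
We verify the next claim along with the recursion.

\begin{claim}
For every $\eta\in\B(K\restriction\alpha)$, some $f\in\B(T\restriction\alpha)$ satisfies $f(\gamma)=\eta\restriction\gamma$ for all $\gamma\in C_\alpha$.
\end{claim}
\begin{proof}
Choose increasing nodes $t_\gamma\in T_\gamma$ for $\gamma\in C_\alpha$,
letting the term after $t_\gamma$ extend $t_\gamma\conc\langle\eta\restriction\gamma\rangle$.
At $\beta\in\acc(C_\alpha)$, the union of the earlier terms takes the value $\eta\restriction\gamma$ at every $\gamma\in C_\beta$.
If $\beta\in S$, then $\eta\restriction\beta\neq\eta_\beta$, because the former is in $K_\beta$.
So the union is not forbidden. As $\beta\notin E$, it belongs to $T_\beta$.
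\end{proof}

Taking $\eta\in K_\alpha$ shows that $T_\alpha\neq\emptyset$.
For $\alpha\in S$, taking $\eta:=\eta_\alpha$ gives a forbidden function, and hence a vanishing $\alpha$-branch.
For $\alpha\notin S$, we have $T_\alpha=\B(T\restriction\alpha)$. So $V(T)=V^-(T)=S$, which proves (1).

Now assume the hypothesis of (2). Call $D\s T$ \emph{dense open} if it is upward closed and every node has an extension in $D$.

\begin{claim}\label{meet}
Let $\langle D_j\mid j<\kappa\rangle$ be dense open subsets of $T$. For club many $\alpha$ and every $y\in T\restriction\alpha$,
there is an increasing sequence $\langle\gamma_i\mid i<\theta\rangle$ cofinal in $\alpha$ with the following property.
Whenever $j_i\le\gamma_i$ for all $i<\theta$, some non-forbidden $f\in\B(T\restriction\alpha)$ extends $y$
and satisfies $f\restriction\gamma_{i+1}\in D_{j_i}$ for all $i<\theta$.
\end{claim}
\begin{proof}
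For $\gamma<\kappa$, choose $g(\gamma)>\gamma$ such that, for every $j\le\gamma$,
every node of $T_{\gamma+1}$ has an extension in $D_j$ at each level from $g(\gamma)$ on.
Let $\alpha$ be a limit ordinal closed under $g$.
Choose an increasing continuous sequence $\langle\gamma_i\mid i<\theta\rangle$ in $C_\alpha$, cofinal in $\alpha$,
with $\gamma_0>\dom(y)$ and $\gamma_{i+1}\ge g(\gamma_i)$.

Let $t_0\in T_{\gamma_0}$ extend $y$, and let $t_{i+1}\in T_{\gamma_{i+1}}\cap D_{j_i}$ extend $t_i\conc\langle0\rangle$.
At a limit $i<\theta$, let $t_i$ be the union of the earlier terms.
It takes the value $0$ on a cofinal subset of $C_{\gamma_i}$, while a nonempty sequence is never equal to $0$.
So $t_i$ is not forbidden, and $t_i\in T$ because $\gamma_i\notin E$.
For the same reason, $f:=\bigcup_{i<\theta}t_i$ is not forbidden.
\end{proof}

Apply the claim with $\cf(\alpha)>\mu$ and $j_i:=i$.
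It shows that, for every $\mu<\kappa$, the intersection of $\mu$ many dense open sets is dense open.

Let $A\s T$ be a maximal antichain. For $x\in T$, let $O_x$ be the set of $y\in T$ with $\dom(y)\ge\dom(x)$ such that $x*y$ extends an element of $A$.
This set is dense open: if $t\in T$ extends both $x*y$ and an element of $A$, then $y*t\in O_x$.
Hence $D_j:=\bigcap_{x\in T\restriction(j+1)}O_x$ is dense open for each $j<\kappa$.
Choose $\alpha\in E$ in the club given by Claim~\ref{meet} such that $\Omega_\alpha=A\cap(T\restriction\alpha)$.
Taking $j_i:=\gamma_i$, we get a non-forbidden $f$ such that $x*f$ extends an element of $\Omega_\alpha$ for every $x\in T\restriction\alpha$.
So $T_\alpha$ was defined by the first option, and each of its nodes extends an element of $\Omega_\alpha$.
Therefore $A\s T\restriction\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc}]
Every member of $\vspec(\kappa)$ is non-subtle by Lemma~\ref{subtle}. The converse is Theorem~\ref{second}(1).
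\end{proof}

\section{The spectrum in $\mathsf L$}\label{sec4}

We quote the following properties of $\mathsf L$.

\begin{fact}\label{L}
Assume $\mathsf V=\mathsf L$.
\begin{enumerate}
\item $\mathsf{GCH}$ holds, $\square_\lambda$ holds for every infinite cardinal $\lambda$, and $\diamondsuit(E)$ holds for every stationary $E\s\kappa$ \cite{Jen}.
\item If $\kappa=\lambda^+$, then $\p(\kappa,2,{\sq},\kappa,\{E^\kappa_{\ge\cf(\lambda)}\})$ holds \cite[Corollary~1.10(5)]{BR}.
\item If $\kappa$ is inaccessible and not weakly compact, then $\square(E)$ holds for some stationary $E\s\acc(\kappa)$ \cite[\S6]{Jen}.
\item In $(3)$, $E$ can be found inside any given stationary set \cite{Zem}; see also \cite{BW}.
\end{enumerate}
\end{fact}

Clause~(4) is needed only for the inaccessible case of Theorem~\ref{thmb}.
To apply Theorem~\ref{first} at a successor cardinal, we need an auxiliary tree with few branches.

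\begin{lemma}\label{few}
If $\kappa=\lambda^+$ and $\square_\lambda$ holds, then there is a streamlined $\kappa$-tree $K$ such that $V^-(K)=\acc(\kappa)$
and $|\B(K\restriction\alpha)|\le\lambda$ for every $\alpha\in E^\kappa_{>\omega}$.
\end{lemma}
\begin{proof}
Let $\langle C_\beta\mid\beta\in\acc(\kappa)\rangle$ witness $\square_\lambda$.
For $\xi<\beta$, put $\eta_\beta(\xi):=(\otp(C_\beta),C_\beta\cap\xi)$, and let $K$ consist of the proper initial segments of the $\eta_\beta$'s.
For $\alpha<\beta$, the set $C_\beta\cap\alpha$ is either finite, or the union of a finite set and some $C_\delta$ with $\delta\le\alpha$.
So for each $\alpha$ there are at most $\lambda$ such sets, and $K$ is a $\kappa$-tree.

Let $\alpha<\beta$ be in $\acc(\kappa)$. If $\eta_\alpha=\eta_\beta\restriction\alpha$,
then $C_\alpha$ is a proper initial segment of $C_\beta$ of the same order type, which is impossible.
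Thus $\eta_\alpha\notin K$, and $V^-(K)=\acc(\kappa)$.

Finally, let $\cf(\alpha)>\omega$. An element of $\B(K\restriction\alpha)$ has the form $\xi\mapsto(\tau,C\cap\xi)$ with $\tau\le\lambda$ and $C\s\alpha$,
where for each $\xi<\alpha$ there is $\beta>\xi$ with $C\cap\xi=C_\beta\cap\xi$.
There are at most $\lambda$ possibilities for a bounded $C$.
An unbounded $C$ is a club in $\alpha$ with $C\cap\delta=C_\delta$ for all $\delta\in\acc(C)$.
As $\acc(C)\cap\acc(C_\alpha)$ is cofinal in $\alpha$, this gives $C=C_\alpha$.
\end{proof}

\begin{cor}\label{succor}
Assume $\mathsf V=\mathsf L$ and $\kappa=\lambda^+$. If $S\s\acc(\kappa)$ and $E^\kappa_{\ge\cf(\lambda)}\s S\cup\tr(S)$,
then $V(T)=S$ for some splitting, uniformly homogeneous $\kappa$-Souslin tree $T$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{first} with $X:=E^\kappa_{\ge\cf(\lambda)}$ and the tree $K$ of Lemma~\ref{few}.
Let $\alpha\in\acc(\kappa)\setminus S$. If $\cf(\alpha)<\cf(\lambda)$, then (i) holds by $\mathsf{GCH}$. Otherwise, (ii) holds.
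\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
$(1)\implies(2)$: A uniformly homogeneous tree $T$ is normal and has $V(T)=V^-(T)$.

$(2)\implies(3)$: If a club were disjoint from $V^-(\mathbf T)$, then normality would let us build a $\kappa$-branch by recursion along that club
(this is \cite[Proposition~2.5]{RYY}). So $S$ is stationary.
The remaining assertions follow from Lemmas \ref{subtle} and \ref{count}.

$(3)\implies(1)$: For $\kappa$ inaccessible, use Theorem~\ref{second}(2) and Fact~\ref{L}.
For $\kappa=\lambda^+$, add to $S$ the nonstationary set $E^\kappa_{\ge\cf(\lambda)}\setminus(S\cup\tr(S))$, and use Corollary~\ref{succor}.
\end{proof}

To pass from homogeneous trees to arbitrary ones, we take a sum of two trees, as was done for $S=\emptyset$ in \cite[Theorem~5.10]{RYY}.

\begin{proof}[Proof of Theorem~\ref{thma}]
Each of (1) and (2) implies (3), by Lemmas \ref{subtle} and \ref{count}. Here we use the fact that $\tr(V^-(\mathbf T))$ is disjoint from $E^\kappa_\omega$.
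Now assume (3). We find a normal splitting $\kappa$-Souslin tree as required.

$\br$ Suppose that $\kappa=\lambda^+$ and $\cf(\lambda)=\omega$.
Corollary~\ref{succor} applies to $S\cup E^\kappa_\omega$.
This set is equivalent to $S$, and it equals $S$ if $E^\kappa_\omega\s S$.

$\br$ Suppose that $\kappa=\lambda^+$ and $\cf(\lambda)>\omega$.
Put $S_0:=S\cup E^\kappa_\omega$ and $S_1:=S\cup E^\kappa_{>\omega}$.
Then $E^\kappa_{\ge\cf(\lambda)}$ is contained in both $\tr(S_0)$ and $S_1$, so Corollary~\ref{succor} applies to both sets.

$\br$ Suppose that $\kappa$ is inaccessible. Take $E$ from Fact~\ref{L}(3).
The $\square(E)$-sequence witnesses that $E$ is not subtle.
Split $E$ into disjoint stationary sets $E_0,E_1$, and put $S_i:=S\cup E_i$.
By Lemma~\ref{subtle}, $S_i$ is not subtle. As $\square(E_i)$ and $\diamondsuit(E_i)$ hold, Theorem~\ref{second}(2) applies to $S_i$.

In the last two cases, we have normal splitting $\kappa$-Souslin trees $T^0,T^1$ with $V(T^i)=S_i$.
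Their sum is again normal, splitting and Souslin, and $V(T^0+T^1)=S_0\cap S_1=S$ by \eqref{ops}.
\end{proof}

\section{A full spectrum without Souslin trees}\label{sec5}

This section is devoted to Theorem~\ref{thmd}.
As in Kunen's model \cite[\S3]{Kun}, we add a tree in such a way that adding branches to it restores weak compactness.
Destroying unwanted objects while retaining such a resurrection is familiar from work on squares and stationary reflection \cite{CFM}.
Here we add $\kappa^+$ many trees, each of them a generic subtree of a diagonal product of the earlier ones.
The diagonal product at stage $\delta$ adds a branch to every $\kappa$-tree of that stage,
and we will see that a generic subtree of it then produces large antichains.
The first tree remains Aronszajn.

We start with the least weakly compact cardinal $\kappa$. It is not subtle, since a subtle cardinal has weakly compact cardinals below it \cite{JK}.
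After the usual preparatory iteration, as in \cite[\S3]{Kun}, we may assume that $\kappa$ is weakly compact in every extension by $\add(\kappa,1)$.
A witness to non-subtlety remains a witness in every extension in which $\kappa$ is regular.
Call the prepared model $\mathsf V$.

For each nonzero $\xi<\kappa^+$, fix a map $e_\xi:\kappa\to\xi$ that takes every value $\kappa$ many times.
Define trees $F^\xi$ by recursion on $\xi<\kappa^+$, writing $x[\beta]$ for the predecessor of $x$ at level $\beta$.
Let $F^0:={}^{<\kappa}2$. For $\xi>0$, let
$$F^\xi_\alpha:=\prod_{i<\alpha}F^{e_\xi(i)}_\alpha,\qquad x[\beta]:=\langle x_i[\beta]\mid i<\beta\rangle.$$
We call the $x_i$ the \emph{components} of $x$.
By induction on $\xi$, each $F^\xi$ is a $\kappa$-tree in which every branch of limit length $\alpha<\kappa$ has exactly one upper bound at level $\alpha$.
We call this bound its \emph{limit}.

An \emph{approximation of height $\gamma$} in $F^\xi$ is the downward closure of a nonempty subset of $F^\xi_\gamma$.
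The members of that subset are its \emph{top nodes}.
A subtree $s'$ \emph{end-extends} such an approximation $s$ if $s$ is the set of nodes of $s'$ of height at most $\gamma$.

\begin{defn}\label{Q}
A condition in $\mathbb Q$ is a function $q$ with $0\in\dom(q)\in[\kappa^+]^{<\kappa}$ such that, for some $\gamma_q<\kappa$:
\begin{enumerate}
\item $q(\xi)$ is an approximation of height $\gamma_q$ in $F^\xi$, for every $\xi\in\dom(q)$;
\item for every nonzero $\xi\in\dom(q)$, we have $e_\xi[\gamma_q]\s\dom(q)$, and $x_i\in q(e_\xi(i))$ for all $x\in q(\xi)$ and $i<\h(x)$;
\item every non-top node of $q(0)$ has both of its immediate successors in $q(0)$,
and for each limit $\alpha\le\gamma_q$, at most one $\alpha$-branch of $q(0)$ vanishes.
\end{enumerate}
Let $q'\le q$ if $\dom(q')\supseteq\dom(q)$ and $q'(\xi)$ end-extends $q(\xi)$ for all $\xi\in\dom(q)$.
For $1\le\delta\le\kappa^+$, let $\mathbb Q_\delta:=\{q\in\mathbb Q\mid\dom(q)\s\delta\}$.
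\end{defn}

\begin{lemma}\label{extend}
Suppose that $q\in\mathbb Q$, $p\in\mathbb Q_\delta$, $p\le q\restriction\delta$, and $a\in[\kappa^+]^{<\kappa}$.
Then $p$ and $q$ have a common extension $q'$ of height $\gamma_p$ with $a\s\dom(q')$.
Its domain is the closure of $\dom(p)\cup\dom(q)\cup a$ under the maps $\xi\mapsto e_\xi(i)$ for $i<\gamma_p$.
\end{lemma}
\begin{proof}
That closure has size less than $\kappa$. Define $q'$ on it by recursion.
For $\xi\in\dom(p)$, put $q'(\xi):=p(\xi)$.
For any other $\xi$, let $q'(\xi)$ consist of all $x\in F^\xi$ of height at most $\gamma_p$ such that:
\begin{itemize}
\item $x_i\in q'(e_\xi(i))$ for all $i<\h(x)$;
\item if $\xi\in\dom(q)$, then $x[\min\{\h(x),\gamma_q\}]\in q(\xi)$.
\end{itemize}
This set is nonempty and downward closed. By induction, it end-extends $q(\xi)$ when $\xi\in\dom(q)$.
It remains to extend a given $x\in q'(\xi)$ to height $\gamma_p$.
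If $\xi\in\dom(q)$ and $\h(x)<\gamma_q$, first extend $x$ to a top node of $q(\xi)$.
Then extend each component to a top node of the relevant $q'(e_\xi(i))$, and choose arbitrary top nodes as the missing components.
\end{proof}

Given $q$ and $\gamma\ge\gamma_q$, let $p\in\mathbb Q_1$ be obtained by adding to $q(0)$ all extensions of its top nodes up to height $\gamma$.
The condition constructed in Lemma~\ref{extend} from $q$ and $p$, with $a=\emptyset$, is the \emph{free extension} of $q$ to height $\gamma$.
So the height and the domain of a condition can be enlarged at will, within each $\mathbb Q_\delta$.

The lemma also shows that $\mathbb Q_\delta$ is a regular suborder of $\mathbb Q$, with reduction $q\mapsto q\restriction\delta$.
If two conditions of equal height agree on their common domain, then their union is a condition.
As $\kappa^{<\kappa}=\kappa$, the $\Delta$-system lemma now gives the $\kappa^+$-cc.

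Let $G$ be $\mathbb Q$-generic, and put $G_\delta:=G\cap\mathbb Q_\delta$ and $T^\xi:=\bigcup\{q(\xi)\mid q\in G,\ \xi\in\dom(q)\}$.
Each $T^\xi$ is a normal subtree of $F^\xi$ of height $\kappa$. For $1\le\delta<\kappa^+$, define in $\mathsf V[G_\delta]$ the normal tree
$$\Pi^\delta:=\{x\in F^\delta\mid x_i\in T^{e_\delta(i)}\text{ for all }i<\h(x)\}.$$
We also view $\Pi^\delta$ as a notion of forcing in which higher nodes are stronger.

\begin{lemma}\label{resurrect}
For $1\le\delta<\kappa^+$, the iteration $\mathbb Q_\delta*\dot\Pi^\delta$ is forcing equivalent to $\add(\kappa,1)$.
\end{lemma}
\begin{proof}
Let $\mathbb P$ consist of the pairs $(q,r)$ such that $q\in\mathbb Q_\delta$, $r$ is a function with $\dom(r)\in[\kappa]^{<\kappa}$, and:
\begin{enumerate}
\item[(a)] for each $i\in\dom(r)$, $e_\delta(i)\in\dom(q)$ and $r(i)$ is a top node of $q(e_\delta(i))$;
\item[(b)] for each $\xi\in\dom(q)$, every top node of $q(\xi)$ equals $r(i)$ for some $i$ with $e_\delta(i)=\xi$.
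\end{enumerate}
Let $(q',r')\le(q,r)$ if $q'\le q$, $\dom(r')\supseteq\dom(r)$, and $r'(i)$ extends $r(i)$ for all $i\in\dom(r)$.
Since the fibers of $e_\delta$ have size $\kappa$, any pair satisfying (a) can be made to satisfy (b) by enlarging $\dom(r)$.
It follows that $(q,r)\mapsto q$ is a projection from $\mathbb P$ onto $\mathbb Q_\delta$.

\begin{claim}
$\mathbb P$ is $\kappa$-closed.
\end{claim}
\begin{proof}
Let $\langle(q_k,r_k)\mid k<\mu\rangle$ be decreasing, where $\mu<\kappa$ is a limit ordinal.
If the heights are eventually constant, take unions over a tail of the sequence.

Otherwise, let $\alpha$ be the supremum of the heights. For $\xi\in\bigcup_k\dom(q_k)$, let $t^\xi$ be the union of the trees $q_k(\xi)$.
Let $q(\xi)$ consist of $t^\xi$ and the limits of all its $\alpha$-branches.
If $x$ is such a limit and $\xi>0$, then each $x_i$ is the limit of an $\alpha$-branch of $t^{e_\xi(i)}$. So Clause~(2) of Definition~\ref{Q} holds, and Clause~(3) is clear.
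For $i\in\bigcup_k\dom(r_k)$, let $r(i)$ be the limit of the branch determined by the nodes $r_k(i)$.
By (b), every node of $t^\xi$ lies below some $r(i)$ with $e_\delta(i)=\xi$, which gives Clause~(1).
Enlarging $\dom(r)$ to secure (b), we obtain a lower bound.
\end{proof}

In particular, $\mathbb Q_\delta$ adds no sequences of ordinals of length less than $\kappa$.
In $\mathsf V[G_\delta]$, let $\mathbb R$ be the ${<}\kappa$-support product of $\langle T^{e_\delta(i)}\mid i<\kappa\rangle$.
Then $\Pi^\delta$ is dense in $\mathbb R$.
Moreover, $\mathbb P$ is dense in $\mathbb Q_\delta*\dot{\mathbb R}$.
To see this, extend the first coordinate so that it decides the second and contains all the nodes occurring in it.
Then raise these nodes to the top level and secure (b).

Finally, $\mathbb P$ is atomless by Definition~\ref{Q}(3), and it has size $\kappa$.
An atomless $\kappa$-closed poset of size $\kappa$ is equivalent to $\add(\kappa,1)$; see \cite[\S14]{Cum}.
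\end{proof}

By the $\kappa^+$-cc, every sequence of ordinals of length at most $\kappa$ in $\mathsf V[G]$ belongs to $\mathsf V[G_\delta]$ for some $\delta<\kappa^+$.
So $\mathbb Q$ adds no sequences of ordinals of length less than $\kappa$, and $\kappa$ is strongly inaccessible in $\mathsf V[G]$.

\begin{lemma}\label{generic}
Let $1\le\delta<\kappa^+$. Let $\mathbb S_\delta$ be the set of approximations in $F^\delta$ that are contained in $\Pi^\delta$, ordered by end-extension.
If $D\in\mathsf V[G_\delta]$ is dense in $\mathbb S_\delta$, then $T^\delta$ end-extends a member of $D$.
\end{lemma}
\begin{proof}
Let $\dot D$ be a $\mathbb Q_\delta$-name for $D$ that is forced to be dense, and let $q\in\mathbb Q$ have $\delta$ in its domain.
Then $q\restriction\delta$ forces $q(\delta)\in\mathbb S_\delta$.
Find $p\le q\restriction\delta$ in $\mathbb Q_\delta$ and an approximation $s$ end-extending $q(\delta)$ such that $p\Vdash s\in\dot D$.
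Let $\gamma$ be the height of $s$. We may assume that $\gamma_p\ge\gamma$ and $e_\delta[\gamma]\s\dom(p)$.
Then the components of the nodes of $s$ belong to the corresponding trees of $p$.
So cutting all trees of $p$ at height $\gamma$ and placing $s$ at coordinate $\delta$ gives a condition $q^*\in\mathbb Q_{\delta+1}$ with $p\le q^*\restriction\delta$.

By Lemma~\ref{extend}, $p$ and $q^*$ have a common extension $p'\in\mathbb Q_{\delta+1}$.
As $p'\le q\restriction(\delta+1)$, the same lemma gives a common extension of $p'$ and $q$.
That condition forces that $T^\delta$ end-extends $s\in\dot D$. The conclusion follows by density.
\end{proof}

\begin{lemma}\label{nosouslin}
In $\mathsf V[G]$, every $\kappa$-Aronszajn tree has an antichain of size $\kappa$.
\end{lemma}
\begin{proof}
Let $U$ be such a tree, with underlying set $\kappa$. Fix a nonzero $\delta<\kappa^+$ with $U\in\mathsf V[G_\delta]$.
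By Lemma~\ref{resurrect}, $\Pi^\delta$ forces over $\mathsf V[G_\delta]$ that $\kappa$ is weakly compact.
So there is a $\Pi^\delta$-name $\dot b\in\mathsf V[G_\delta]$ for a $\kappa$-branch through $U$. Put
$$U':=\{u\in U\mid\text{some }x\in T^\delta\text{ forces }u\in\dot b\}.$$
This set is downward closed.

\begin{claim}\label{thin}
Suppose that $u\in U$ has $\kappa$ many extensions and $\beta_0<\kappa$.
For some $\beta\ge\beta_0$, the set $U'\cap U_\beta$ is nonempty and omits an extension of $u$ of level $\beta$.
\end{claim}
\begin{proof}
Work in $\mathsf V[G_\delta]$, and let $s\in\mathbb S_\delta$.
By Kurepa's lemma \cite[Proposition~7.9]{Kan}, a tree of height $\kappa$ whose levels all have size less than some fixed $\mu<\kappa$ has a $\kappa$-branch.
As $U$ is Aronszajn and $\kappa$ is inaccessible, there is $\beta\ge\beta_0$ such that $u$ has more than $|s|$ many extensions in $U_\beta$.

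Extend each top node $x$ of $s$ to a node $x'\in\Pi^\delta$ that decides the element of $\dot b\cap U_\beta$, say as $u_x$.
We may take all the $x'$ to have the same height.
Their downward closure $s'$ is a member of $\mathbb S_\delta$ that end-extends $s$.

So the approximations $s'$ obtained in this way are dense, and by Lemma~\ref{generic}, $T^\delta$ end-extends one of them.
For this $s'$, every node of $T^\delta$ is comparable with some $x'$.
Hence $U'\cap U_\beta$ is exactly the set of the $u_x$, which is nonempty and has size at most $|s|$.
\end{proof}

Some node of $U$ has $\kappa$ many extensions, so the claim shows that $U'$ meets every level.
Let $A$ be the set of minimal elements of $U\setminus U'$. It is an antichain.
Suppose that $A\s U\restriction\beta$ for some $\beta<\kappa$.
As $|U'|=\kappa$, there is $u\in U'\cap U_\beta$ with $\kappa$ many extensions.
By Claim~\ref{thin}, one of these extensions lies outside $U'$, and therefore extends some $v\in A$.
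Since $v$ has height below $\beta$, it lies below $u$. Then $v\in U'$, a contradiction. Thus $|A|=\kappa$.
\end{proof}

\begin{lemma}\label{aronszajn}
In $\mathsf V[G]$, $T^0$ is a normal splitting $\kappa$-Aronszajn tree with $V(T^0)=\emptyset$.
\end{lemma}
\begin{proof}
By Definition~\ref{Q}(3), $T^0$ is splitting and has at most one vanishing $\alpha$-branch for each limit $\alpha$.
Such a branch misses $\langle0\rangle$ or $\langle1\rangle$, so $V(T^0)=\emptyset$.
It remains to show that $T^0$ has no $\kappa$-branch.

Let $\epsilon<2$. Say that $x\in F^0_{\gamma+1}$ \emph{ends with $\epsilon$} if $x(\gamma)=\epsilon$.
For $\xi>0$, say that $x\in F^\xi_{\gamma+1}$ \emph{ends with $\epsilon$} if all of its components do.
Let $q^+$ denote the free extension of a condition $q$ to height $\gamma_q+1$.

\begin{claim}\label{ends}
For $\xi\in\dom(q^+)$ and $\epsilon<2$, every node of $q^+(\xi)$ of height $\gamma_q$ has an immediate successor in $q^+(\xi)$ that ends with $\epsilon$.
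\end{claim}
\begin{proof}
We use induction on $\xi$; the case $\xi=0$ is clear.
For $\xi>0$, apply the induction hypothesis to each component of the given node, and to one node of height $\gamma_q$ in $q^+(e_\xi(\gamma_q))$.
The resulting tuple is in $q^+(\xi)$, by the definition of the free extension.
\end{proof}

Suppose that $q_0$ forces that $\dot c:\kappa\to2$ has all its proper initial segments in $T^0$.
Given $q_n$, put $\gamma_n:=\gamma_{q_n}$, and choose $q_{n+1}\le q_n^+$ deciding $\dot c\restriction(\gamma_n+1)$.
Let $\alpha:=\sup_n\gamma_n$, and let $c\in{}^\alpha2$ be the union of the decided values.
For $\xi\in\bigcup_n\dom(q_n)$, let $t^\xi$ be the union of the trees $q_n(\xi)$.

Define $q(\xi)$ by recursion on $\xi$, by adding to $t^\xi$ the limits of some of its $\alpha$-branches.
For $\xi=0$, add all limits other than $c$.
For $\xi>0$, add those limits $x$ with $x_i\in q(e_\xi(i))$ for all $i<\alpha$.
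Clauses (2) and (3) of Definition~\ref{Q} hold.

To verify Clause~(1), call the limit $x$ of an $\alpha$-branch of $t^\xi$ \emph{good} if $x[\gamma_n+1]$ ends with $1-c(\gamma_n)$ for all large enough $n$.
For $\xi=0$, a good node is different from $c$. For $\xi>0$, the components of a good node are good.
By induction on $\xi$, every good node belongs to $q(\xi)$.
Now let $y\in t^\xi$, say $y\in q_m(\xi)$. For $n=m,m+1,\ldots$ in turn, extend the current node to a top node of $q_n(\xi)$,
and then use Claim~\ref{ends} to extend it to a node of $q_n^+(\xi)\s q_{n+1}(\xi)$ that ends with $1-c(\gamma_n)$.
The limit is a good node above $y$.

So $q$ is a condition below all the $q_n$. It forces both $\dot c\restriction\alpha=c$ and $c\notin T^0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmd}]
Work in $\mathsf V[G]$. There $\kappa$ is strongly inaccessible and not subtle, and Lemma~\ref{nosouslin} shows that there are no $\kappa$-Souslin trees.
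Let $S\s\acc(\kappa)$. As $S$ is not subtle, Theorem~\ref{second}(1) gives a normal splitting $\kappa$-tree $T$ with $V(T)=S$.
By Lemma~\ref{aronszajn} and \eqref{ops}, $T^0\otimes T$ is a normal splitting $\kappa$-Aronszajn tree with $V(T^0\otimes T)=S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW} H.~Brickhill and P.~D. Welch,
\emph{Generalisations of stationarity, closed and unboundedness, and of Jensen's $\square$}, arXiv:1908.05920.

\bibitem{BR} A.~M. Brodsky and A.~Rinot,
\emph{A microscopic approach to Souslin-tree constructions, Part I}, Ann. Pure Appl. Logic \textbf{168} (2017), 1949--2007.

\bibitem{Cum} J.~Cummings,
\emph{Iterated forcing and elementary embeddings}, in: Handbook of Set Theory, Springer, 2010, 775--883.

\bibitem{CFM} J.~Cummings, M.~Foreman and M.~Magidor,
\emph{Squares, scales and stationary reflection}, J. Math. Log. \textbf{1} (2001), 35--98.

\bibitem{Jen} R.~B. Jensen,
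\emph{The fine structure of the constructible hierarchy}, Ann. Math. Logic \textbf{4} (1972), 229--308.

\bibitem{JK} R.~B. Jensen and K.~Kunen,
\emph{Some combinatorial properties of $L$ and $V$}, manuscript, 1969.

\bibitem{Kan} A.~Kanamori,
\emph{The Higher Infinite}, second edition, Springer, 2003.

\bibitem{Kun} K.~Kunen,
\emph{Saturated ideals}, J. Symbolic Logic \textbf{43} (1978), 65--76.

\bibitem{MO} MathOverflow,
\emph{Souslin trees and weakly compact cardinals}, question posted in March 2014.

\bibitem{RS} A.~Rinot and R.~Shalev,
\emph{A guessing principle from a Souslin tree, with applications to topology}, arXiv:2104.09150.

\bibitem{RYY} A.~Rinot, S.~Yadai and Z.~You,
\emph{The vanishing levels of a tree}, arXiv:2309.03821.

\bibitem{RYuan} A.~Rinot, Z.~You and J.~Yuan,
\emph{A new model for all $C$-sequences are trivial}, arXiv:2504.06794.

\bibitem{Zem} M.~Zeman,
\emph{More fine structural global square sequences}, Arch. Math. Logic \textbf{48} (2009), 825--835.

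\end{thebibliography}
\end{document}
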